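# A Deterministic $O(\sqrt{\log n})$-Approximation for Sparsest Cut in $m^{1+\delta}$ Time

Claude

*Autonomous unpublished manuscript*

## Abstract

For every fixed $\delta>0$, we give a deterministic $O(m^{1+\delta})$ time algorithm that approximates sparsest cut within a factor $O(\sqrt{\log n})$ on graphs with $n$ vertices, $m\ge n$ edges and polynomially bounded capacities. The same bounds hold for balanced separator. Up to the dependence on $\delta$, this matches the randomized algorithm of Sherman [FOCS '09] and the best ratio known in polynomial time. To our knowledge, no deterministic subquadratic algorithm with ratio $o(\log n)$ was known, even for sparse graphs.

We use the deterministic minimum-cost flow algorithm of van den Brand et al. [FOCS '23], and our two components loosely parallel its design. A chain of alternating vertex and edge reductions replaces the random sketch of the heat kernel. Random projections are replaced by a single unverified candidate, which is revised only after an observed failure.

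## 1 Introduction

Let $G=(V,E)$ be an undirected graph with $n$ vertices, $m\ge n$ edges and nonnegative integer capacities. Write $\mathrm{cap}(S)$ for the capacity leaving $S\subseteq V$. The *sparsest cut problem* asks for a cut minimizing $\mathrm{cap}(S)/\min\{|S|,|V\setminus S|\}$. It underlies graph partitioning, divide-and-conquer algorithms and expander decompositions.

Leighton and Rao [LR99] gave an $O(\log n)$-approximation. Arora, Rao and Vazirani [ARV09] improved the ratio to $O(\sqrt{\log n})$, and Sherman [She09] attained it with about $n^\delta$ maximum flow computations. Maximum flow now has a deterministic almost-linear time algorithm [BCK+23], but Sherman's reduction is randomized.

Fast deterministic algorithms have lagged behind. Chuzhoy et al. [CGL+20] obtained ratio $(\log n)^{O(1/\delta^2)}$ in time $m^{1+\delta}$, and Chuzhoy [Chu23] obtained a fixed polylogarithmic ratio in time $m^{1+o(1)}$. Deterministic constant-factor multicommodity flow [HLS24] puts the Leighton–Rao ratio within reach in time $m^{1+\delta}$. That route ends there, because the flow-cut gap is $\Omega(\log n)$ on expanders. This paper reaches $O(\sqrt{\log n})$ deterministically.

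**Paper Organization.** The rest of this section covers the randomized algorithms, our results, our approach and related work. Section 2 gives preliminaries and Section 3 an overview. Section 4 reduces our results to two components. Sections 5 and 6 build the first, and Section 7 builds the second.

### 1.1 Randomized Sparsest Cut Algorithms

**Cut-matching games and matrix multiplicative weights.** Polylogarithmically many flows give ratio $O(\log^2n)$ [KRV09], and even $O(\log n)$ [AK07, OSVV08]. These algorithms embed an expander in $G$ piece by piece, guided by a random walk on the part built so far. They access the dense walk matrix through random vectors. Using all $n$ basis vectors instead takes quadratic time.

**Chaining.** Sherman concatenates matchings obtained from correlated Gaussian directions; see also [Kol24]. The analysis takes a union bound over all pairs of vertices. Enforcing these events by conditional expectations again takes quadratic time.

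### 1.2 Our Results

Capacities are bounded by $n^{O(1)}$ throughout.

**Theorem 1.1 (Sparsest cut).** For every fixed $\delta\in(0,1)$, a deterministic algorithm finds a $2^{O(1/\delta^2)}\sqrt{\log n}$-approximate sparsest cut in time $O(m^{1+\delta})$.

**Theorem 1.2 (Balanced separator).** Let $\mathrm{OPT}$ be the least capacity of a cut with at least $n/3$ vertices on each side. In the same time, a deterministic algorithm finds a cut with at least $n/4$ vertices on each side and capacity at most $2^{O(1/\delta^2)}\sqrt{\log n}\cdot\mathrm{OPT}$.

Letting $\delta$ tend to zero slowly gives ratio $(\log n)^{1/2+o(1)}$ in time $m^{1+o(1)}$. Our dependence on $\delta$ is worse than Sherman's $O(\delta^{-1/2})$.

### 1.3 Our Approach

We use the flow algorithm of [BCK+23], and our components loosely parallel two ideas from its design.

**Removing randomness from sketching.** The data structure of [BCK+23] is a chain that alternates vertex and edge sparsification, with an explicit expander standing in for a random sample. We build such a chain for a factorization of the heat kernel, alternately reducing its columns and its nonzero entries. We cannot afford the losses of path embeddings, so both reductions choose signs of small spectral discrepancy.

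**Removing randomness from projections.** Instead of sampling forests, [BCK+23] commits to one forest, changes it when it visibly fails, and bounds the number of changes by a game. We treat dimension reduction in a similar way. We never check that a projection is good for all pairs. If it misleads the algorithm, the failure exposes many violated pairs, and this can happen only $n^{O(\delta)}$ times.

### 1.4 Additional Related Work

**Signings and sparsification.** Bilu and Linial [BL06] studied signings of small spectral norm. Li and Vaughn [LV26] derandomize matrix sampling for graphs in time $m^{1+o(1)}+\widetilde O(n^2)$ at constant accuracy. Our signing lemma combines the digit-by-digit pairing of [BKW03] with Cauchy–Schwarz. It is related to short cycle decompositions [CGP+18] and to the local certificates of [OS19]. We also use derandomized squaring [RV05].

**Chaining and spanners.** Lemma 7.2 adapts Barak and Steurer's proof [BS16] of the structure theorem of [ARV09]. Our bound on failures is the sparsity of parallel greedy spanners [HHT23, BHHT25], which is close in spirit to the distanced matching game [Chu23].

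## 2 Preliminaries

**General notation.** We write $\log$ for $\log_2$ and $\|\cdot\|$ for the Euclidean or spectral norm. Let $\langle M,N\rangle=\operatorname{tr}(M^\top N)$, let $|M|$ be the entrywise absolute value, and let $\Pi=I-\mathbf 1\mathbf 1^\top/n$. If $|A|$ has row sums at most $r$ and its column $a$ has sum at most $r'\mu_a$, then Cauchy–Schwarz gives
$$\|A\operatorname{diag}(\mu)^{-1/2}\|\le\sqrt{rr'}.\tag{1}$$

**Graphs.** We merge parallel edges of $G$, so $m\le n^2$. For a weighted graph $H$ on $V$, $L_H$ is its Laplacian and $H(S)$ is the weight leaving $S$.

**Parameters.** Fix an integer $k=\Theta(1/\delta)$ larger than a suitable absolute constant. We assume $n$ is large in terms of $k$, since smaller instances can be solved by brute force. Let $b$ be the least power of two with $b\ge n^{1/k}$, and put
$$d=\log b,\qquad h=\lceil\sqrt d\,\rceil .$$
The exponent in $b^{O(1)}$ is always an absolute constant. Constants in $O_k(\cdot)$ may depend on $k$. The target expansion $\alpha$ is a power of two between $n^{-O(1)}$ and $n^{O(1)}$.

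**Fact 2.1 (Explicit objects).** For $N\ge1$ and $\lambda\in(0,1/2]$, each of the following can be built deterministically in time nearly linear in its size.

1. A regular multigraph on $N$ vertices whose normalized adjacency matrix is within $\lambda$ of $\mathbf 1\mathbf 1^\top/N$ in norm, and whose degree is a power of two bounded by $\lambda^{-O(1)}$. (Take a power of a constant-degree expander [GG81, CGL+20] padded with loops.)
2. A list of $(\log(2N)/\lambda)^{O(1)}$ vectors $\xi\in\{\pm1\}^N$ with $|\mathbb E\,\xi_i\xi_j|\le\lambda$ for $i\ne j$ [NN93].
3. A 4-wise independent list of $N^{O(1)}$ vectors in $\{\pm1\}^N$ [ABI86].

**Lemma 2.2 (Cut or matching).** Given disjoint $A,B\subseteq V$ with $|A|\le|B|$ and a slack $z'\ge0$, a deterministic $m^{1+o(1)}$ time algorithm returns one of the following:

- a cut with $\mathrm{cap}(S)<\alpha(\min\{|S|,|V\setminus S|\}-z')$;
- a weighted graph $M$ between $A$ and $B$ with $O(m)$ edges, degrees at most $1$, total weight at least $|A|-z'$, and $M(S)\le\mathrm{cap}(S)/\alpha$ for all $S$.

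*Proof.* Divide all capacities by $\alpha$. Attach a source to $A$ and a sink to $B$ by unit edges. Compute an exact maximum flow in deterministic $m^{1+o(1)}$ time [BCK+23, Theorem 1.1]. If its value is at least $|A|-z'$, let $M$ record the endpoints of a path decomposition, found with link-cut trees [ST83]. Otherwise a minimum cut satisfies $\mathrm{cap}(S)/\alpha<|A\cap S|-|B\cap S|-z'$. The difference $|A\cap S|-|B\cap S|$ is at most $|S|$ and at most $|B\setminus S|$. ∎

**Computational Model.** Words have polylogarithmically many bits. Graph weights and stored sparse matrices are exact dyadic numbers of $O_k(\log n)$ bits. Only the sketch in Section 4 is computed approximately.

## 3 Technical Overview

We maintain a Laplacian $L$ that is a combination of demand graphs whose cuts are bounded by those of $G$. Each round needs a sketch of the heat kernel of $L$, and a new demand graph whose edges are long in that sketch.

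**The sketch.** The kernel $e^{-L}$ has roughly $\operatorname{tr}e^{-L}$ significant eigenvalues. We find a *nonnegative* matrix $F$ with about that many columns such that $FF^\top\approx e^{-sL}$, for a constant $s$. Nonnegativity lets a short list of almost pairwise independent signs replace Gaussian vectors. The resulting error is small relative to $\operatorname{tr}e^{-L}$. It is therefore harmless for $e^{-KL}$, where $K$ is a large constant, unless the trace drops sharply between times $1$ and $K$. In that case multiplying $L$ by $K$ already makes progress.

**The demand graph.** In dimension $d=\log b$ we can try every sign direction, and chaining becomes a greedy path packing. To reach this dimension we use $d$ balanced cuts that respect a list of pairs known to be close. Either the packed paths join pairs that really are far apart, or they add $\Omega(n)$ pairs to the list.

## 4 Cut Framework

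Fix $\alpha$ and a number $z$ with $0\le z\le10^{-7}n$.

**Definition 4.1.** A cut is *sparse* if its smaller side $S$ has $|S|>z$ and $\mathrm{cap}(S)<\alpha|S|$. A weighted graph $H$ on $V$ is *admissible* if its degrees are at most $1$ and, for all $S$,
$$H(S)\le h\cdot\mathrm{cap}(S)/\alpha+z+|S|/\log n .$$

The two components are as follows. Both algorithms are deterministic.

**Theorem 4.2 (Heat kernel factorization).** There are $\gamma=2^{-O(k)}\le1$ and $s=2^{O(k)}$, depending only on $n$ and $k$, with the following property. Given a Laplacian $L$ with $mb^{O(1)}$ nonzeros and $\|L\|\le\log^2n$, in time $mb^{O(1)}$ we can compute a nonnegative matrix $F$ with at most $\min\{n,\,b^8\operatorname{tr}e^{-L}\}$ columns such that
$$\|F\|\le2,\qquad\|FF^\top-e^{-sL}\|\le n^{-\gamma}.$$

**Theorem 4.3 (Demand oracle).** There is $c=2^{-O(k^2)}$ with the following property. Given vectors $(v_u)_{u\in V}$ of dimension $b^{O(1)}$ with Gram matrix $X$, in time $m^{1+o(1)}b^{O(1)}$ we can find either a sparse cut or an admissible $H$ with $mb^{O(1)}$ edges and $\langle L_H,X\rangle\ge c\,\langle\Pi,X\rangle$.

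**The Algorithm.** Let $K$ be the least power of two with $K\ge1+2s/\gamma$, and let $T=\lceil8\ln b/c\rceil$. Start with $L=0$ and run $k+1$ phases. A phase performs the following round $T$ times and then sets $L\gets KL$.

1. Compute $F$ by Theorem 4.2, and let $Y=e^{-(K-s)L/2}F$.
2. Take the list $\Xi$ of Fact 2.1(2) with $\lambda=b^{-10}$, and set $v_u=|\Xi|^{-1/2}\big((Y\xi)_u\big)_{\xi\in\Xi}$.
3. Call Theorem 4.3. If it returns a sparse cut, stop. Otherwise set $L\gets L+L_H/(2K)$.

The matrix $Y$ is never formed. Each $Y\xi$ is evaluated to additive error $n^{-10}$ by a Taylor series of polylogarithmic length.

At all times $L$ is a nonnegative combination of admissible Laplacians with total coefficient at most
$$\omega=(k+1)K^{k+1}T=2^{O(k^2)}\ln b .$$
Hence $\|L\|\le2\omega\le\log^2n$, and the total time is $m^{1+o(1)}b^{O(1)}$.

**Analysis.** Write $Z(t)=\operatorname{tr}(\Pi e^{-tL})$.

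**Lemma 4.4.** Suppose $1+Z(1)\le2bZ(K)$. If $M=\Pi$, or $M=L_H$ for an admissible $H$, then the Gram matrix $X$ of the sketch satisfies $|\langle M,X-e^{-KL}\rangle|=o(Z(K))$.

*Proof.* In both cases $0\preceq M\preceq2\Pi$ and $\||M|\|\le2$. Since $Z(K)\ge1/(2b)$, the numerical error is negligible. We may thus take $X=Y\,\mathbb E[\xi\xi^\top]\,Y^\top$.

The matrix $Y$ is nonnegative, has norm at most $2$, and has $N\le2b^9Z(K)$ columns. Therefore
$$|\langle M,X-YY^\top\rangle|\le b^{-10}(Y\mathbf 1)^\top|M|(Y\mathbf 1)\le8b^{-10}N\le16Z(K)/b .$$
With $R=e^{-(K-s)L/2}$, we also have
$$|\langle M,YY^\top-e^{-KL}\rangle|=|\langle RMR,\,FF^\top-e^{-sL}\rangle|\le2n^{-\gamma}Z(K-s).$$
Finally, $Z$ is log-convex, so $Z(K-s)\le Z(K)\,(Z(1)/Z(K))^{s/(K-1)}\le n^{\gamma/2}Z(K)$. ∎

**Lemma 4.5.** There is $C=2^{O(k^2)}$ such that, if the algorithm finds no sparse cut, every $S$ with $|S|\le n/2$ satisfies
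$$|S|\le C\big(\sqrt{\log n}\cdot\mathrm{cap}(S)/\alpha+z\big).\tag{2}$$

*Proof.* We show by induction that $Z(1)\le b^{k-j}$ after phase $j$. For $j=0$ this holds because $n\le b^k$.

Adding a Laplacian to $L$ never increases any $Z(t)$. So in every round of phase $j\le k+1$ we have $Z(K)\le Z(1)\le b^{k-j+1}$. Consider a round with $Z(K)>b^{k-j}$. Lemma 4.4 applies, and with Theorem 4.3 it gives $\langle L_H,e^{-KL}\rangle\ge cZ(K)/2$.

Apply the Golden–Thompson inequality on $\mathbf 1^\perp$, together with $e^{-L_H/2}\preceq I-L_H/4$. The new value of $Z(K)$ is at most
$$Z(K)-\tfrac14\langle L_H,e^{-KL}\rangle\le(1-c/8)Z(K).$$
Thus $Z(K)\le b^{k-j}$ after $T$ rounds, and scaling $L$ completes the induction.

At the end $Z(1)\le1/b$, so $L\succeq(\ln b)\Pi$. By admissibility,
$$\tfrac12|S|\ln b\le\mathbf 1_S^\top L\mathbf 1_S\le\omega\big(h\cdot\mathrm{cap}(S)/\alpha+z+|S|/\log n\big).$$
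The last term is absorbed by the left side for large $n$. ∎

*Proof of Theorem 1.1.* Let $z=0$. Try the $O(\log n)$ powers of two $\alpha$ from below $1/n$ to a sufficiently large polynomial, and return the best cut found. Let $\psi$ be the optimum. Whenever $\alpha>C\sqrt{\log n}\,\psi$, inequality (2) fails for an optimal cut, so we find a cut of expansion below $\alpha$. This gives ratio $2C\sqrt{\log n}$. If $\psi=0$, the smallest $\alpha$ gives a cut of capacity zero. A suitable $k=\Theta(1/\delta)$ gives the time bound. ∎

*Proof of Theorem 1.2.* Again try all $\alpha$, and consider the least one exceeding $24C\sqrt{\log n}\cdot\mathrm{OPT}/n$. Start with $V'=V$. While $|V'|>3n/4$, run the algorithm on $G[V']$ with $z=|V'|\min\{10^{-7},1/(24C)\}$, and remove the smaller side of the cut it returns.

The optimal cut leaves at least $n/12$ vertices of $V'$ on each side, which violates (2). So every run returns a sparse cut, and there are $O_k(1)$ runs. At the end $3n/8<|V'|\le3n/4$ and $\mathrm{cap}(V')<\alpha n$. ∎

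## 5 Deterministic Signings

Let $g$ be the largest power of two with $g^{3k}\le b$, and let $\tau=9g^{-2^{-3k}}$. Let $\varepsilon$ be the least power of two with $\varepsilon\ge\tau\log^2n$. Then
$$b^{-1/2}\le\tau\le\varepsilon\le n^{-2^{-O(k)}} .$$
For a vector $x$ on one side of a bipartite multigraph $J$, put $\|x\|_J^2=\sum_u(\deg_J(u)+b^2)x_u^2$.

**Lemma 5.1 (Signing).** Suppose we are given bipartite multigraphs with $S\le n^3/2$ edges in total. Each edge carries a variable, and no variable occurs twice in the same graph. In time $Sb^{O(1)}$ we can assign signs $\sigma$ to the variables so that, for each given graph $J$ and all $x,y$,
$$\Big|\sum_{e=(u,w)\in J}\sigma_ex_uy_w\Big|\le\tau\|x\|_J\|y\|_J .$$

A graph of parallel edges *balances* a set $P$ of variables, in the sense that $|\sum_{i\in P}\sigma_i|\le\tau(|P|+b^2)$. All our applications have $S\le mb^{O(1)}\le n^3/2$.

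*Proof.* Split each vertex into $\lceil\deg/b^2\rceil$ copies of degree at most $b^2$, and direct the edges from left to right. It suffices to make each signed adjacency matrix have norm at most $\tau b^2$. Name the vertices of each graph by $3k$ digits in base $b$.

*A tree of digraphs.* Each graph is the root of a tree of depth $3k$. A node $J$ at depth $j$ is a digraph with three properties:

- its in-degrees and out-degrees are at most $b^2$;
- its arcs carry nonempty, pairwise disjoint sets of variables;
- the two ends of each arc agree in their first $j$ digits.

Let $\chi_a$ be the product of the signs on arc $a$, and let $M_J=\sum_a\chi_a\mathbf 1_{\mathrm{head}(a)}\mathbf 1_{\mathrm{tail}(a)}^\top$.

To form the children, group the arcs by their head and by digit $j+1$ of their tail. Divide each group into *bundles* of exactly $g$ arcs, leaving fewer than $g$ over. Partition the pairs of arcs in each bundle into $g-1$ perfect matchings.

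The child $J_i$ has one arc for each pair $\{a,a'\}$ in the $i$-th matching of each bundle. This arc joins the tails of $a$ and $a'$, in either direction, and carries the union of their variables. Each arc of $J$ is used at most once in $J_i$, so the three properties persist. Each tree has at most $g^{3k}\le b$ leaves, and it does not depend on the signs.

*From children to parent.* Suppose $\|M_{J_i}\|\le\nu b^2$ for all $i$, where $\nu\ge1/g$. The leftover arcs have in-degree at most $bg$. By (1) they contribute norm at most $\sqrt{b^3g}\le b^2\sqrt\nu$.

Let $M'$ be the contribution of the bundled arcs, and put $t_a=\chi_ax_{\mathrm{tail}(a)}$ for a unit vector $x$. Each head has at most $b^2/g$ bundles, so
$$\|M'x\|^2\le\frac{b^2}g\sum_{\text{bundles }B}\Big(\sum_{a\in B}t_a\Big)^2\le\frac{b^2}g\Big(b^2+2\sum_{i=1}^{g-1}x^\top M_{J_i}x\Big)\le3\nu b^4 .$$
Hence $\|M_J\|\le3\sqrt\nu\,b^2$. Iterating $\nu\mapsto3\sqrt\nu$ shows that, if all leaves have norm at most $b^2/g$, the root has norm at most $\tau b^2$.

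*The leaves.* All arcs of a leaf are loops. For each leaf and each vertex with loops, we need $|\sum_a\chi_a|\le b^2/g$, where the sum runs over at most $b^2$ loops. There are $Q\le Sb$ such tests. Following [Rag88], let $t=1/(2g)$ and
$$\Phi=\sum_{\text{tests}}\Big(\prod_a(1+t\chi_a)+\prod_a(1-t\chi_a)\Big).$$
The arcs of one test carry disjoint sets. So under uniformly random signs, the conditional expectation of a product is the product over the arcs whose variables are all fixed. In particular $\mathbb E\,\Phi=2Q$.

Fix the variables one by one without increasing the conditional expectation. This takes time $Sb^{O(1)}$ in exact arithmetic and ends with $\Phi\le2Q$. Since $\ln(1+r)\ge r-r^2$ for $|r|\le1/2$, every test satisfies
$$\Big|\sum_a\chi_a\Big|\le tb^2+\ln(2Q)/t\le b^2/g .\qquad∎$$

### 5.1 Reducing Entries

**Lemma 5.2 (Rounding).** Let $A\ge0$ have at most $mb^{O(1)}$ nonzeros, row sums at most $2$, and column sums at most $2\mu_a$, where $\mu_a\ge1$. Let $\Lambda\ge b^2$ be a power of two. In time $\mathrm{nnz}(A)\,b^{O(1)}$ we can round each entry up or down to a multiple of $1/\Lambda$ so that the result $\widetilde A$ satisfies
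$$\|(\widetilde A-A)\operatorname{diag}(\mu)^{-1/2}\|\le\varepsilon .$$
Each row sum changes by at most $\varepsilon$, and the sum of column $a$ by at most $\varepsilon\mu_a$.

*Proof.* We clear the bits from the lowest upward, as in [LSV86]. Suppose all entries are multiples of $2^{-j}<1/\Lambda$. The odd multiples form a bipartite graph $J$. Sign its edges by Lemma 5.1, also balancing each row and each column, and add $2^{-j}\sigma_e$ to each such entry.

Inductively the row sums are at most $3$ and the column sums at most $3\mu_a$. So $2^{-j}(\deg_J+b^2)$ is at most $4$ at a row and at most $4\mu_a$ at column $a$. One bit therefore obeys the three bounds with $4\tau$ in place of $\varepsilon$. There are $O_k(\log n)$ bits. ∎

### 5.2 Reducing Columns

**Lemma 5.3 (Halving).** Let $\mu$ and $D$ be powers of two with $1\le\mu\le b^{k+1}$ and $b^4\le D\le2b^5$. Let $S_a\subseteq V$ be at most $n$ sets, each of size at most $\mu D$, with each vertex in at most $D$ of them. In time $nb^{O(1)}$ we can find signs with
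$$\Big\|\sum_a\sigma_a\mathbf 1_{S_a}\mathbf 1_{S_a}^\top\Big\|\le15\tau\mu D^2,\qquad\Big\|\sum_a\sigma_a\mathbf 1_{S_a}\Big\|_\infty\le2\tau D .$$

*Proof.* We first partition $V$ into $q=\mu D/b^2\le nb^{O(1)}$ classes $V_p$, by $\log q$ rounds of bisection. Each round signs the vertices by Lemma 5.1 so as to balance all current sets $S_a\cap V_p$. An intersection of size $\ell$ splits into parts of size at most $(\ell+\tau(\ell+b^2))/2$. Since $\tau\log q=o(1)$, in the end $|S_a\cap V_p|\le3b^2$ for all $a,p$.

Let $P$ be the normalized adjacency matrix of an expander on the $q$ classes, from Fact 2.1(1) with $\lambda=\tau$. For a unit vector $x$, let $t_{a,p}=\sum_{u\in S_a\cap V_p}x_u$. Then $\sum_{a,p}t_{a,p}^2\le3b^2D$. For any signs it follows that
$$\Big|\sum_a\sigma_a(\mathbf 1_{S_a}^\top x)^2-q\sum_{p,p'}P_{pp'}\sum_a\sigma_at_{a,p}t_{a,p'}\Big|\le3\tau qb^2D .\tag{3}$$

For each $(p,p')$ with $P_{pp'}>0$ and each $i,j\le3b^2$, form a bipartite graph between $V_p$ and $V_{p'}$. It has an edge with variable $a$ from the $i$-th vertex of $S_a\cap V_p$ to the $j$-th vertex of $S_a\cap V_{p'}$, whenever both exist. No variable repeats within a graph, and there are $nb^{O(1)}$ edges in total.

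Apply Lemma 5.1 to these graphs, also balancing $\{a:u\in S_a\}$ for each $u$. The balancing gives the second bound. For fixed $(p,p')$, summing $\deg(u)+b^2$ over $i,j$ gives at most $3b^2D+9b^6\le12b^2D$. Therefore
$$\Big|\sum_a\sigma_at_{a,p}t_{a,p'}\Big|\le6\tau b^2D\big(\|x_{V_p}\|^2+\|x_{V_{p'}}\|^2\big).$$
As $P$ is doubly stochastic, the second term in (3) has absolute value at most $12\tau qb^2D$. Substituting $qb^2=\mu D$ finishes the proof. ∎

## 6 The Heat Kernel Chain

This section proves Theorem 4.2. Put $\zeta=\operatorname{tr}e^{-L}\ge1$. We first need a sparse walk matrix whose small eigenvalues lie far below its approximation error.

**Lemma 6.1.** In time $mb^{O(1)}$ we can compute a symmetric doubly stochastic matrix $W$ with $b^{O(1)}$ nonzeros per row such that:

1. $\|W-e^{-pL}\|=O_k(\sqrt\varepsilon)$, where $p=2^{O(k)}$ depends only on $n$ and $k$;
2. at most $b\zeta$ eigenvalues of $W$ exceed $b^{-4}$ in absolute value.

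*Proof.* For a symmetric doubly stochastic $M$, define $\mathrm{Round}(M)$ as follows. Apply Lemma 5.2 to $(1-\varepsilon)M$ with $\Lambda=b^2$, symmetrize, and increase the diagonal to make the row sums $1$. The result is the walk matrix of a $2b^2$-regular multigraph, and it is within $4\varepsilon$ of $M$.

Choose $j$ with $\varepsilon^{-1/2}\le2^j<2\varepsilon^{-1/2}$, so that $2^j\ge\|L\|$. Start from $\mathrm{Round}(I-L/2^j)$ and apply $M\mapsto\mathrm{Round}(M^2)$ a total of $j$ times. Call the result $W_0$. Squaring at most doubles an error, and $|e^{-x}-(1-x/2^j)^{2^j}|\le2^{-j}$ on $[0,2^j]$. Hence
$$\|W_0-e^{-L}\|\le\varepsilon_0:=17\sqrt\varepsilon .$$
Let $r\le\zeta/\varepsilon_0\le b\zeta$ count the eigenvalues of $e^{-L}$ above $\varepsilon_0$. By Weyl's inequality, the $(r+1)$-st singular value of $W_0$ is at most $\theta_0:=2\varepsilon_0$.

Now let $W_{i+1}$ be a derandomized square of $W_i$ [RV05]. That is, at each vertex place an expander with $\lambda=\theta_i^2$ on its list of neighbors, and take the union of these expanders. Placing complete graphs with loops would give $W_i^2$, so $\|W_{i+1}-W_i^2\|\le\theta_i^2$. The $(r+1)$-st singular value of $W_{i+1}$ is therefore at most $\theta_{i+1}:=2\theta_i^2$.

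Stop at the first $\ell$ with $\theta_\ell\le b^{-4}$, and set $W=W_\ell$ and $p=2^\ell$. Since $2\theta_i=(2\theta_0)^{2^i}$, we have $p=2^{O(k)}$, and the accumulated error is $O(p\varepsilon_0)$. Since $\theta_{i+1}\le\theta_i^{3/2}$, we have $\prod_{i<\ell}\theta_i^{-1}\le\theta_{\ell-1}^{-3}\le b^{12}$. So the degree of $W$ is $b^{O(1)}$. ∎

**The Algorithm.** We maintain a nonnegative matrix $A$ with rows indexed by $V$. Each column $a$ has a *mass* $\mu_a$, which is a power of two, and $F=A\operatorname{diag}(\mu)^{-1/2}$. Initially $A=I$ and all masses are $1$. We perform the following stage $k+1$ times.

1. **Walk.** Set $A\gets WA$.
2. **Classify.** Call an entry *large* if it exceeds $b^{-5}$. Column $a$ is *heavy* if its large entries sum to more than $\mu_a/b$, and *light* otherwise. Erase the large entries of the light columns.
3. **Reduce entries.** Apply Lemma 5.2 with $\Lambda=b^5$. All nonzero entries of light columns now equal $b^{-5}$.
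4. **Reduce columns.** Repeat the following $d$ times. Let $1/\Lambda$ be the common nonzero value in the light columns, and group these columns by mass. In each group apply Lemma 5.3 to the supports with $D=2\Lambda$. Negate the signs if needed so that at most half are positive. Delete the negative columns, and double both the entries and the mass of each positive column.

*Proof of Theorem 4.2.* We first check that row sums stay at most $2$ and column sums at most $2\mu_a$. Consider the largest row sum and the largest ratio of a column sum to its mass. Both start at $1$, and Steps 1 and 2 do not increase them. Step 3 adds at most $\varepsilon$ to each. Step 4 preserves the column ratios. It calls Lemma 5.3 $O_k(\log^2n)$ times, and each call changes a row sum by at most $4\tau$. So both quantities remain at most $1+O_k(\varepsilon)$.

Masses grow by a factor of at most $b$ per stage. In Step 4, a support has size at most $2\mu\Lambda=\mu D$, and a vertex lies in at most $D$ supports. Thus all uses of Lemmas 5.2 and 5.3 are valid. Also $\|F\|\le2$ by (1). Each stage ends with at most $2nb^5$ nonzeros and takes time $nb^{O(1)}$.

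*Accuracy.* By Lemma 6.1, Step 1 turns $FF^\top$ into $e^{-pL}FF^\top e^{-pL}$, up to error $O_k(\sqrt\varepsilon)$. Step 2 changes $F$ by at most $\sqrt{2/b}$ in norm, by (1). Step 3 changes it by at most $\varepsilon$. Each call in Step 4 adds to $FF^\top$ the matrix
$$\frac1{\mu\Lambda^2}\sum_a\sigma_a\mathbf 1_{S_a}\mathbf 1_{S_a}^\top,$$
whose norm is at most $60\tau$. With $s=2p(k+1)$ we conclude that $\|FF^\top-e^{-sL}\|=O_k(\sqrt\varepsilon)\le n^{-\gamma}$ for some $\gamma=2^{-O(k)}$.

*Number of columns.* Suppose a stage starts with $N$ columns. Splitting the spectrum of $W$ at $b^{-4}$ bounds the Frobenius norm after Step 1:
$$\|WF\|_{\mathrm F}^2\le4(b\zeta+b^{-8}N).$$
A heavy column contributes at least $b^{-5}(\mu_a/b)/\mu_a=b^{-6}$ to the left side. So there are at most $4b^7\zeta+N/b$ heavy columns. At most $N/b$ light columns survive Step 4. The stage therefore leaves at most $2N/b+4b^7\zeta$ columns. After $k+1$ stages at most $n(2/b)^{k+1}+8b^7\zeta\le b^8\zeta$ remain. ∎

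## 7 The Project-and-Revise Game

This section proves Theorem 4.3. Call $n$ points *$\rho$-spread* if at least a $\rho$ fraction of the ordered pairs are at distance at least $\rho$. Call a sign vector $\xi$ *good* for such points if the $\lceil\rho n/100\rceil$ lowest and the $\lceil\rho n/100\rceil$ highest inner products with $\xi$ are separated by a gap of at least $\rho/2$.

**Lemma 7.1.** For $\rho$-spread points, a 4-wise independent $\xi$ is good with probability at least $\rho/8$.

*Proof.* Paley–Zygmund gives $\Pr[|\langle\xi,x\rangle|\ge\|x\|/2]\ge3/16$ for every $x$. So for a random pair and a random $\xi$, the two projections differ by at least $\rho/2$ with probability at least $3\rho/16$. If $\xi$ is not good, every such pair includes one of at most $2\rho n/100$ extreme points. These pairs form at most a $\rho/25$ fraction, and $3\rho/16-\rho/25\ge\rho/8$. ∎

### 7.1 Chaining in Low Dimension

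Fix the absolute constants $\rho_1=1/8000$, $c_1=\rho_1^2/6400$ and $\eta=\rho_1c_1/16$.

**Lemma 7.2.** Suppose we are given $d$ cuts, each with at least $n/4000$ vertices on both sides. Call a pair of vertices *separated* if at least $\eta^2d$ of the cuts split it. In time $m^{1+o(1)}b^{O(1)}$ we can find either a sparse cut or an admissible $H$ of total weight at least $c_1n/6$, supported on at most $nb^3$ separated pairs.

*Proof.* Let $y_u\in\{0,d^{-1/2}\}^d$ record the sides of $u$. A pair is separated exactly when $\|y_u-y_w\|\ge\eta$. Squared distances are at most $1$ and have mean at least $1/4000$, so the points are $\rho_1$-spread.

*Matchings.* Enumerate all $b$ vectors $\xi\in\{\pm1\}^d$. For each good pair $\{\xi,-\xi\}$, apply Lemma 2.2 to the two extreme sets, which have size $a=\lceil\rho_1n/100\rceil$. Use slack $a/2\ge z$, so that a returned cut is sparse.

Otherwise, round the matching by Lemma 5.2 with $\Lambda=b^2$, and view each unit $b^{-2}$ as an edge. This gives a multigraph with degrees at most $2b^2$ and at least $ab^2/4$ edges. The weight leaving $S$ is the sum of the degrees in $S$ minus twice the weight inside $S$. Rounding therefore changes it by at most $2\varepsilon|S|$.

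Let $U$ be the union of these multigraphs. It has degrees at most $b^3$, and it has at least $c_1nb^3$ edges by Lemma 7.1. Moreover,
$$U(S)\le b^3\big(\mathrm{cap}(S)/\alpha+2\varepsilon|S|\big).$$

*Packing.* Choose a maximal multiset of paths in $U$ subject to three conditions:

- each path has at most $h$ edges and joins a separated pair;
- each edge is used at most $h$ times;
- each vertex is an endpoint at most $b^3$ times.

To compute it, process the $b$ possible values of $y_u$ in turn. For one value, the sources and the permitted sinks are fixed sets. Run depth-first search in $h+1$ layered copies of $U$, deleting dead ends and exhausted edges and endpoints. Shortcut each walk found to a path. Resources only decrease, so dead ends stay dead, and the total time is $nb^{O(1)}$.

Let $H$ join the endpoints of each path with weight $b^{-3}$. Its degrees are at most $1$, and $H(S)\le hb^{-3}U(S)$. So $H$ is admissible.

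*The packing is large.* Suppose there are fewer than $c_1nb^3/6$ paths. Delete the exhausted edges and all edges at exhausted vertices. This removes at most three edges per path, so the remaining graph $U'$ has at least $c_1nb^3/2$ edges. By maximality, $\|y_u-y_w\|<\eta$ whenever $u$ and $w$ are within $h$ hops in $U'$.

Let $M_\xi$ consist of the surviving edges that came from $\{\xi,-\xi\}$. Give each weight $1/(2b^2)$ and direct it toward the larger value of $\langle\xi,y\rangle$. Weighted in-degrees and out-degrees are at most $1$, and $M_{-\xi}$ is the reverse of $M_\xi$. For uniform $\xi$, the expected total weight of $M_\xi$ is at least $c_1n/2$.

For $0\le t\le h$, define
$$f_t(u)=\max\{\langle\xi,y_w-y_u\rangle:\ w\text{ is within }t\text{ hops of }u\text{ in }U'\}.$$
Then $f_0=0$ and $f_t(u)\le\eta\sqrt d$. Resampling $\xi_i$ as $\xi_i'$ lowers $f_t(u)$ by at most $|\xi_i-\xi_i'|\cdot|(y_w-y_u)_i|$, where $w$ is the maximizer. So the Efron–Stein inequality gives $\operatorname{Var}f_t(u)\le2\eta^2$.

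We have $f_{t+1}(u)\ge f_t(u)$, and $f_{t+1}(u)\ge f_t(w)+\rho_1/2$ for each arc $(u,w)$ of $M_\xi$. Take the convex combination of these bounds given by the arc weights, and sum over $u$:
$$\sum_uf_{t+1}(u)\ge\sum_uf_t(u)+\frac{\rho_1}2\,\mathrm{weight}(M_\xi)+\sum_uf_t(u)\big(\mathrm{in}_\xi(u)-\mathrm{out}_\xi(u)\big).$$
The factor $\mathrm{in}_\xi(u)-\mathrm{out}_\xi(u)$ has mean zero and absolute value at most $1$. Each term of the last sum thus has expectation at least $-\sqrt2\,\eta$. The middle term has expectation at least $4\eta n$. Hence $\mathbb E\sum_uf_h(u)\ge2\eta nh$, which contradicts $f_h\le\eta\sqrt d$. ∎

### 7.2 Bounding the Revisions

We use the following known bound, proved in Appendix A for completeness.

**Lemma 7.3 ([HHT23, BHHT25]).** Let $M_1,M_2,\ldots$ be matchings on $n$ vertices. Suppose each edge of $M_i$ joins vertices at distance more than $2k$ in $\bigcup_{j<i}M_j$. Then the matchings have at most $kn^{1+1/k}$ edges in total.

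*Proof of Theorem 4.3.* If all vectors coincide, return the empty graph. Otherwise translate and scale so that $\sum_uv_u=0$ and $\sum_u\|v_u\|^2=n$. We need an admissible $H$ whose *energy* $\sum_{uw}H_{uw}\|v_u-v_w\|^2$ is at least $cn$. Let $o$ be the coordinatewise median of the vectors.

*Case 1: at least half of the vectors lie within $1/10$ of $o$.* Let $B$ be the set of these vertices and $A=V\setminus B$. Apply Lemma 2.2 with slack $z$, so that a returned cut is sparse. Otherwise add $O(n)$ edges between $A$ and $B$, of total weight at most $z$, to make every degree in $A$ equal to $1$ while keeping those in $B$ at most $1$. The resulting $H$ is admissible. Since $\sum_u\|v_u-o\|^2\ge n$, its energy is at least
$$\sum_{u\in A}\Big(\tfrac12\|v_u-o\|^2-\tfrac1{100}\Big)\ge n/3 .$$

*Case 2: otherwise.* We claim that the vectors are $\rho$-spread for $\rho=1/40$. Suppose a ball of radius $\rho$ about some point $x$ contained $2n/3$ vectors. In each coordinate, at least $n/6$ of them would be at least as far from $x$ as $o$ is. Summing over coordinates gives $\|o-x\|\le\sqrt6\,\rho$. Since $(1+\sqrt6)\rho<1/10$, we would be in Case 1. This proves the claim.

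Let $\Gamma=2^{O(k^2)}$ be a power of two with $\log\Gamma>2k(2k+1)/\eta^2$, and put $\beta=\rho^2/(16\Gamma)$. Call a pair *close* if $\|v_u-v_w\|\le\beta$.

Consider the following random cut. Draw a good $\xi$ from the list in Fact 2.1(3), and cut the projections at a uniform point of the gap. Both sides have at least $n/4000$ vertices. By Lemma 7.1, a close pair is split with probability at most $(8/\rho)\cdot\beta\cdot(2/\rho)=1/\Gamma$. So for any weighted set of close pairs, some such cut splits at most a $1/\Gamma$ fraction of the weight. We find one by sweeping along each good $\xi$.

The algorithm keeps a graph $N$ of close pairs, initially empty, and repeats three steps.

1. **Project.** Give each edge of $N$ weight $1$. Choose $d$ cuts in turn as above. After each cut, multiply the weights of the edges it splits by $\Gamma$.
2. **Try.** Apply Lemma 7.2 to these cuts. If it finds a sparse cut, return it. If at least half the weight of $H$ is on pairs that are not close, return $H$.
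3. **Revise.** Otherwise, add to $N$ a maximal matching among the close pairs of $H$.

A returned $H$ has energy at least $\beta^2c_1n/12$. We may therefore take $c=\beta^2c_1/12=2^{-O(k^2)}$.

It remains to bound the number of revisions. In Step 1 the total weight at most doubles with each cut. So it ends at most $n^22^d\le2^{(2k+1)d}$. Each edge of $N$ is thus split by at most $(2k+1)d/\log\Gamma<\eta^2d/(2k)$ cuts. Consequently every separated pair is at distance more than $2k$ in $N$, and the matchings of Step 3 satisfy the hypothesis of Lemma 7.3.

In Step 3 the close pairs have total weight at least $c_1n/12$ and degrees at most $1$. A maximal matching among them has at least $c_1n/24$ edges. Hence there are $O(kb)$ revisions, and $N$ always has at most $knb$ edges. The total time is $m^{1+o(1)}b^{O(1)}$. ∎

## A Proof of Lemma 7.3

Call a walk *increasing* if it has $k$ edges and the indices of their matchings strictly increase.

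Suppose two distinct increasing walks have the same start and the same end, and remove their common final edges. Their last edges are now distinct and share a vertex, so they lie in different matchings. The endpoints of the later one are joined by at most $2k-1$ edges of earlier matchings, a contradiction. Hence there are at most $n^2$ increasing walks.

Next, every subgraph with at least $kn/2$ edges contains an increasing walk. To see this, put a token on each vertex and swap tokens across the edges in order of index. Some token moves at least $k$ times. By repeatedly deleting an edge of such a walk, a subgraph with $m'$ edges contains at least $m'-kn/2$ increasing walks.

Suppose the union has $m_0>kn$ edges, and keep each independently with probability $p=kn/m_0$. Taking expectations gives $p^kn^2\ge kn/2\ge n$. Therefore $m_0\le kn^{1+1/k}$. ∎
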